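# The classification of E₀-semigroups is a complete orbit equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of Arveson's classification problem. Cocycle conjugacy of E₀-semigroups, equivalently isomorphism of product systems, is Borel bireducible with the complete orbit equivalence relation. This maximal complexity occurs in each of the types II₀, II₁, …, II_∞ and III. The proof also shows that every Polish group is a quotient of a closed subgroup of the unitary group, which answers a question of Kechris. We also answer two questions of Liebscher.

## 1. Introduction

Arveson showed that E₀-semigroups on $B(\ell^2)$ are classified up to cocycle conjugacy by their product systems, and that type I systems are classified by their index [A1, A2]. He called it the fundamental problem of the theory "to find a complete set of computable invariants for cocycle conjugacy" (quoted in [T1, §2]).

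**Previous results.** Powers found the first examples of types II and III. Tsirelson [T1] constructed a continuum of systems of type II₀ and of type III. Liebscher [L] attached measure types of random sets to product systems, realized all stationary factorizing measure types as invariants, and showed that these invariants are incomplete. Further type III families are due to Bhat and Srinivasan, to Izumi and Srinivasan (see the survey [I]), and recently to Floricel [F]. These works construct and distinguish examples. To my knowledge it was not known whether cocycle conjugacy is even a Borel relation.

An equivalence relation $R$ is *Borel reducible* to $R'$ if some Borel map $\phi$ satisfies $xRy\iff\phi(x)R'\phi(y)$. Among orbit equivalence relations of Borel actions of Polish groups there is one to which all others reduce. Any relation bireducible with it is called a *complete orbit equivalence relation* [G]. Isomorphism of separable C\*-algebras is an example [S]. Another is homeomorphism on the space $\mathcal K$ of nonempty compact subsets of the Hilbert cube [Z].

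**Theorem A.**

1. *Let $\mathsf T$ be one of the types $\mathrm{II}_0,\mathrm{II}_1,\dots,\mathrm{II}_\infty,\mathrm{III}$. There is a Borel map $X\mapsto\alpha^X$ from $\mathcal K$ to E₀-semigroups of type $\mathsf T$ such that $\alpha^X$ and $\alpha^{X'}$ are cocycle conjugate if and only if $X$ and $X'$ are homeomorphic.*
2. *Cocycle conjugacy of all E₀-semigroups is Borel reducible to an orbit equivalence relation.*

*Hence cocycle conjugacy is a complete orbit equivalence relation.*

By the theorems of Friedman–Stanley and Hjorth (see [G]), cocycle conjugacy is therefore a complete analytic set and is not classifiable by countable structures. So in no type other than I is there a Borel assignment of complete invariants that are real numbers, measure classes, countable groups, or countable structures of any kind.

The main construction is geometric. Let $K\neq0$ be a separable complex Hilbert space. An *arrangement* is a nonempty countable set of real hyperplanes $\{x:\operatorname{Re}\langle v,x\rangle=a\}$ in $K$. Two arrangements are *congruent* if a motion $x\mapsto Ux+h$, with $U$ unitary, carries one onto the other.

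**Theorem B.** *Each arrangement $\mathcal H$ in $K$ determines a product system $E(\mathcal H)$ of type $\mathrm{II}_{\dim K}$. Two such systems are isomorphic if and only if the arrangements are congruent.*

Kechris asked whether every Polish group is a quotient of a closed subgroup of $U(\ell^2)$ with the strong topology. Gao and Pestov [GP] proved this for abelian groups. Only recently was any non-universal Polish group shown to induce a complete orbit equivalence relation [DLP].

**Theorem C.** *Every Polish group is a topological quotient of a closed subgroup of $U(\ell^2)$. Moreover, the action of $U(\ell^2)$ on E₀-semigroups by conjugation induces a complete orbit equivalence relation.*

Finally, we answer Questions 9 and 1(a) of [L, §11].

**Theorem D.**

1. *In each of the types $\mathrm{II}_n$ and $\mathrm{III}$ there is a product system that is not isomorphic to its complex conjugate. Such a system is not the $L^2$-system of any stationary factorizing measure type.*
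2. *Liebscher's measure type $\mathcal M^{E,u}$ can depend on the unit $u$.*

**Borrowed ideas.** Section 3 uses McShane's extension formula and an approximate back-and-forth argument of Fraïssé type. Section 4 imitates the Weyl–von Neumann theorem. Extensions of Fock space that are sensitive to drift appear in [T2], where Tsirelson showed that automorphisms need not act transitively on units. The time change and the algebras of closed sets in Section 6 come from [L, §§6.4, 10] and [T1]. Infinite tensor products as a source of type III were suggested in [L] and used in [F].

## 2. Conventions and quoted facts

Inner products are linear in the second variable. We ignore semigroups of automorphisms, which form a single Borel cocycle conjugacy class.

We code an E₀-semigroup by the strongly continuous functions $t\mapsto\alpha_t(e_{ij})$, where $e_{ij}$ are matrix units. The matrix unit relations, locally uniform strong convergence of $\sum_i\alpha_t(e_{ii})$ to $1$, and the semigroup law at rational times are Borel conditions. Thus E₀-semigroups form a standard Borel space.

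A *product system* is a measurable field $(E_t)_{t\ge0}$ of separable Hilbert spaces, with $E_0=\mathbb C$ and a measurable associative product inducing unitaries $E_s\otimes E_t\to E_{s+t}$. A *unit* is a nonzero measurable multiplicative section. For $I=[r,s]\subset[0,T]$ put
$$\mathcal A_I=1_{E_r}\otimes B(E_{s-r})\otimes1_{E_{T-s}}\subset B(E_T).$$
A nonzero vector of $E_T$ is *decomposable* if it is an elementary tensor at every $s\in(0,T)$.

A *local isomorphism* is a unitary $\theta:E_T\to E'_T$, for some $T>0$, with $\theta\mathcal A_{[0,s]}\theta^*=\mathcal A'_{[0,s]}$ for all $s$. Over any partition of $[0,T]$ it is a tensor product of local isomorphisms. It preserves decomposability. No compatibility with time shifts is required.

We use the following standard facts.

**(F1)** [A1, A2] Cocycle conjugacy classes correspond bijectively to isomorphism classes of product systems, compatibly with tensor products. Every unit of $E\otimes F$ is a tensor product of units. Any two units satisfy $\langle u_t,v_t\rangle=e^{ct}$ for some $c\in\mathbb C$. Every Borel circle-valued 2-cocycle on $(0,\infty)$ is the coboundary of a Borel function.

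**(F2)** [L, §3.2] The algebra $\mathcal A_{[0,s]}$ is generated by the algebras $\mathcal A_{[0,r]}$ with $r<s$. The flips $\tau_s(xy)=yx$, where $x\in E_{T-s}$ and $y\in E_s$, are strongly continuous in $s$.

**(F3)** [AW, Gu, A2] Let $\Gamma(I)$ be the symmetric Fock space over $L^2(I,K)$. Write $\Omega$ for the vacuum, $\mathrm e(b)$ for exponential vectors, and $\Lambda(U)$ for second quantization. The spaces $\Gamma_t=\Gamma([0,t])$ form the system of type $\mathrm I_{\dim K}$, with units $e^{ct}\mathrm e(k1_{[0,t]})$.

Put $\Phi(f)=\frac12(a(f)+a^*(f))$ and $W(b)=e^{-2i\Phi(ib)}$. Then $W(b)\Omega$ is the normalization of $\mathrm e(b)$, and
$$W(b)^*\Phi(f)W(b)=\Phi(f)+\operatorname{Re}\langle f,b\rangle .$$
In the state $W(b)\Omega$, the field $\Phi(f)$ is Gaussian with variance $\|f\|^2/4$.

The decomposable vectors of $\Gamma_T$ are the nonzero multiples of exponential vectors. A unitary permuting them has the form $cW(h)\Lambda(U)$. If it is a local isomorphism, then $U$ preserves every $L^2([0,s],K)$. So $U$ is multiplication by a measurable family of unitaries $U(s)$ on $K$.

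**(F4)** Infinite tensor products along unit vectors $(\xi_n)$ and $(\eta_n)$ are canonically identified if $\sum|1-\langle\xi_n,\eta_n\rangle|<\infty$. Let $\zeta$ be a unit vector in $M\otimes\bigotimes_n(M_n,\xi_n)$, and let $x_n$ be a contraction on $M_n$. Then
$$\langle\zeta,x_n\zeta\rangle-\langle\xi_n,x_n\xi_n\rangle\to0 .$$
This follows by approximating $\zeta$ with vectors whose tail is $\bigotimes\xi_n$.

## 3. A generic Lipschitz map on a Hamming cube

Let $Q=[0,1]^{\mathbb N}$. Write $C(X)$ for the real continuous functions on $X$, and fix a countable dense set $D\subset C(Q)$. Let $Y_0$ be the set of finite subsets of $\mathbb N$.

Consider all triples $(A,r,g)$ with $A\subset Y_0$ finite and nonempty, $r\in\mathbb Q_{>0}$, and $g:A\to D$. List them as $(A_w,r_w,g_w)_{w\in\mathbb N}$, each infinitely often. Call $r_w$ the *weight* of $w$, and put
$$Y=\Big\{y\subset\mathbb N:\sum_{w\in y}r_w<\infty\Big\},\qquad d(y,z)=\sum_{w\in y\triangle z}r_w .$$
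This is a complete metric space in which $Y_0$ is dense.

Define $f:Y_0\to C(Q)$ recursively. Set $f(\emptyset)=0$, and for $y\subset\{0,\dots,w-1\}$ set
$$f(y\cup\{w\})=\operatorname{med}\Big(f(y)-r_w,\ \min_{z\in A_w}\big(g_w(z)+d(y,z)\big),\ f(y)+r_w\Big).\tag{1}$$
The minimum and median are taken pointwise on $Q$.

Suppose $f$ is 1-Lipschitz on the subsets of $\{0,\dots,w-1\}$. Then the right side of (1) is 1-Lipschitz in $y$ and lies within $r_w$ of $f(y)$. So $f$ is 1-Lipschitz on the subsets of $\{0,\dots,w\}$. By induction and continuity, $f$ extends to a 1-Lipschitz map on $Y$. For $X\in\mathcal K$ put $f_X(y)=f(y)|_X$.

Call a 1-Lipschitz map $\phi$ from $Y$ to a Banach space $M$ *rich* if it has the following property.

> Let $A\subset Y_0$ be finite and nonempty, $r\in\mathbb Q_{>0}$ and $\delta>0$. Let $g:A\to M$ be 1-Lipschitz with $\max_A\|g-\phi\|<r+\delta$. Then infinitely many $w$ of weight $r$ satisfy $\max_{y\in A}\|\phi(y\triangle\{w\})-g(y)\|<\delta$.

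A rich map has dense range: take $A=\{\emptyset\}$ and $r$ large. Richness is preserved by composition with a surjective isometry of Banach spaces.

**Lemma 1.** *Each $f_X:Y\to C(X)$ is rich.*

*Proof.* Let $A,r,\delta,g$ be given. The function $\operatorname{med}(f_X-r,g,f_X+r)$ is at uniform distance $\delta'<\delta$ from $g$ on $A$. By Tietze's theorem, choose $\tilde g:A\to D$ whose restriction to $X$ is at distance less than $\delta-\delta'$ from $g$.

Since $g$ is 1-Lipschitz, $g(y)=\min_{z\in A}(g(z)+d(y,z))$ for $y\in A$. Minimum and median are 1-Lipschitz for the supremum norm. So (1) shows that all sufficiently large $w$ with $(A_w,r_w,g_w)=(A,r,\tilde g)$ work. ∎

**Lemma 2.** *If $\phi,\phi':Y\to M$ are rich, then $\phi'\circ\gamma=\phi$ for an isometry of the form*
$$\gamma(y)=c'\triangle\sigma(c\triangle y),$$
*where $c,c'\in Y$ and $\sigma$ is a weight-preserving permutation of $\mathbb N$.*

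*Proof.* A *position* consists of $c,c'\in Y_0$ and a weight-preserving bijection $\sigma:S\to S'$ between finite subsets of $\mathbb N$. Its *error* is
$$\max_{y\subset S}\|\phi(c\triangle y)-\phi'(c'\triangle\sigma y)\|.$$
Suppose the error is less than a rational $\varepsilon$, and let $w\notin S$. We make two moves.

First, the map $c'\triangle\sigma y\mapsto\phi(c\triangle y)$, for $y\subset S$, is 1-Lipschitz and within $\varepsilon$ of $\phi'$. Apply richness of $\phi'$ with $r=\varepsilon$ and $\delta=\varepsilon/2$. We get $w_1$ of weight $\varepsilon$ such that replacing $c'$ by $c'\triangle\{w_1\}$ makes the error less than $\varepsilon/2$. Make this replacement.

Second, the map $c'\triangle\sigma y\mapsto\phi(c\triangle y\triangle\{w\})$ is 1-Lipschitz and at distance less than $r_w+\varepsilon/2$ from $\phi'$. Richness gives $w'\notin S'$ of weight $r_w$ such that extending $\sigma$ by $\sigma(w)=w'$ keeps the error below $\varepsilon/2$.

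We have halved the error bound and added $w$ to the domain, while moving $c'$ by only $\varepsilon$. By symmetry we can instead add a prescribed point to the range, moving $c$ by $\varepsilon$.

Start with the empty position and a sufficiently large $\varepsilon$. Alternate the two procedures, always adding the least missing integer. The base points form Cauchy sequences, with limits $c,c'\in Y$, and the bijections increase to a permutation $\sigma$. In the limit, $\phi(c\triangle y)=\phi'(c'\triangle\sigma y)$ for all $y\in Y_0$, and hence for all $y\in Y$. ∎

**Proof of the first assertion of Theorem C.** By Uspenskij's theorem [U], a Polish group $G$ embeds in $\operatorname{Homeo}(Q)$. It therefore embeds in the isometry group of $C(Q)$ with the topology of pointwise convergence. Consider
$$\tilde G=\{(\gamma,g)\in\operatorname{Iso}(Y)\times G: f\circ\gamma=g\circ f\}.$$
This is a closed subgroup of the product, so it is Polish.

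Both $f$ and $g\circ f$ are rich. By Lemma 2, the projection $\tilde G\to G$ is onto. It is therefore open, by the open mapping theorem for Polish groups. Since $f$ has dense range, the other projection embeds $\tilde G$ topologically in $\operatorname{Iso}(Y)$.

The kernel $e^{-d(y,z)}$ is a product of positive definite kernels, one for each $w$. So it equals $\langle\kappa_y,\kappa_z\rangle$ for a total family of unit vectors $\kappa_y$ in a separable Hilbert space. The unitaries $\kappa_y\mapsto\kappa_{\gamma y}$ embed $\operatorname{Iso}(Y)$ topologically in its unitary group. The image of $\tilde G$ is a Polish subgroup, hence closed. ∎

## 4. From compact spaces to arrangements

Let $J=(\mathbb N\times\{0,1\})\cup\{*\}$. For $j=(w,\epsilon)$, put $j(y)=1$ if $1_y(w)=\epsilon$, and $j(y)=0$ otherwise. Define $p_X:Y^2\to\mathbb R^J$ by
$$p_X(y,z)_j=\sqrt{r_w}\,\big(j(y)+2j(z)\big),\qquad p_X(y,z)_*=\|f_X(y)-f_X(z)\|.$$
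Each $w\in(y\triangle y')\cup(z\triangle z')$ contributes between $2r_w$ and $18r_w$ to the squared distance between $p_X(y,z)$ and $p_X(y',z')$. With $\delta=d(y,y')+d(z,z')$, this gives
$$\delta\le\|p_X(y,z)-p_X(y',z')\|_2^2\le18\delta+\delta^2 .\tag{2}$$

Let $(y_i,z_i)_{i\in\mathbb N}$ list $Y_0^2$, each pair infinitely often. Define a real matrix by $a^X(i,j)=p_X(y_i,z_i)_j$. Each entry is continuous in $X$.

**Lemma 3.** *$X$ and $X'$ are homeomorphic if and only if there are permutations $\rho$ of $\mathbb N$ and $\pi$ of $J$ with*
$$\sum_{i,j}|a^{X'}(\rho i,\pi j)-a^X(i,j)|^2<\infty.\tag{3}$$

*Proof.* A homeomorphism gives a surjective isometry $u:C(X)\to C(X')$. Lemmas 1 and 2 give $\gamma$ with $f_{X'}\circ\gamma=u\circ f_X$. By the form of $\gamma$, there is a permutation $\pi$ of $J$ with
$$p_{X'}(\gamma y,\gamma z)_{\pi j}=p_X(y,z)_j .$$
Both sequences $(\gamma y_i,\gamma z_i)$ and $(y_i,z_i)$ visit each nonempty open subset of $Y^2$ infinitely often. Match their indices back and forth, so that the $k$-th matched pair is at distance less than $2^{-k}$. This defines $\rho$, and (2) gives (3).

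Conversely, assume (3). By (2) and completeness of $Y$, the set $p_X(Y^2)$ consists exactly of the limits, in $\ell^2$-distance, of subsequences of the rows of $a^X$. By (3), the distance between corresponding rows tends to zero. So there is a bijection $\Psi$ of $Y^2$ with
$$p_{X'}(\Psi(y,z))_{\pi j}=p_X(y,z)_j .$$

The coordinate $(w,\epsilon)$ has range $\sqrt{r_w}\,\{0,1,2,3\}$, while the coordinate $*$ is unbounded. Hence $\pi$ fixes $*$ and preserves weights. If $\Psi(y,z)=(y',z')$, comparing binary digits gives $(\pi j)(y')=j(y)$ and $(\pi j)(z')=j(z)$ for all $j\ne*$. Thus $\Psi=\gamma\times\gamma$ for a bijection $\gamma$ of $Y$.

The coordinate $*$ now shows that $f_X(y)\mapsto f_{X'}(\gamma y)$ is a well-defined isometry between dense subsets of $C(X)$ and $C(X')$. The Mazur–Ulam and Banach–Stone theorems imply that $X$ and $X'$ are homeomorphic. ∎

Put $V=\mathbb N\times J$ and $K=\ell^2(V;\mathbb C)$. For distinct $v,v'\in V$, let $c(v,v')$ be $1$ if they share a row, $2$ if they share a column, and $0$ otherwise. Put $\lambda^X_v(x)=\operatorname{Re}x_v-a^X(v)$. Let $\mathcal H_X$ consist of the hyperplanes
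$$\{\lambda_v^X=m\}\quad(v\in V,\ m\in\{0,1,3\}),\qquad\{\lambda^X_v+\lambda^X_{v'}=c(v,v')\}\quad(v\ne v').$$

**Proposition 4.** *$\mathcal H_X$ and $\mathcal H_{X'}$ are congruent if and only if $X$ and $X'$ are homeomorphic.*

*Proof.* Given (3), put $\sigma=\rho\times\pi$. Then $g(x)_{\sigma v}=x_v+a^{X'}(\sigma v)-a^X(v)$ defines a congruence.

Conversely, let $g$ be a congruence. The only parallel classes with three members are the triples $\{\lambda_v\in\{0,1,3\}\}$. The only affine symmetry of $\{0,1,3\}$ is the identity. Hence $\lambda^{X'}_{\sigma v}\circ g=\lambda^X_v$ for some permutation $\sigma$ of $V$.

The remaining hyperplanes force $\sigma$ to preserve $c$, so $\sigma=\rho\times\pi$. Evaluating at $0$ gives $a^{X'}(\sigma v)-a^X(v)=\operatorname{Re}g(0)_{\sigma v}$, which is square summable. This is (3). ∎

## 5. From arrangements to product systems

We add point defects to Fock space, labelled by hyperplanes. Immediately after a defect, the field is squeezed so strongly that it determines the hyperplane exactly.

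### Construction

For a unit one-particle vector $e$ and $0<\varepsilon\le1$, let $\chi(e,\varepsilon)$ be the squeezed vacuum. In this state $\Phi(f)$ is a centred Gaussian with variance $\Sigma(f)/4$, where
$$\Sigma(f)=\varepsilon^2(\operatorname{Re}\langle e,f\rangle)^2+\varepsilon^{-2}(\operatorname{Im}\langle e,f\rangle)^2+\|f-\langle e,f\rangle e\|^2 .\tag{4}$$
It is a rescaled Gaussian wave function in the mode $e$, tensored with the vacuum on $e^\perp$. We fix its phase by $\langle\Omega,\chi\rangle>0$.

Let $I_n=[2^{-n-1},2^{-n}]$ and $l_n=2^{-n-1}$, for $n\ge0$. For a hyperplane $H=\{\operatorname{Re}\langle v,\cdot\rangle=a\}$ with $\|v\|=1$, put
$$\xi^H_n=W(av1_{I_n})\,\chi\big(l_n^{-1/2}v1_{I_n},\,l_n\big)\in\Gamma(I_n).$$
This is unchanged when $(v,a)$ is replaced by $(-v,-a)$. For $r>0$, choose $N$ with $2^{-N}\le r$ and put
$$S^H_r=\bigotimes_{n\ge N}\big(\Gamma(I_n),\xi^H_n\big)\otimes\Gamma([2^{-N},r]),\qquad S_r=\bigoplus_{H\in\mathcal H}S_r^H .$$
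Fock factorization identifies the spaces obtained from different $N$. Appending a translated interval gives associative unitaries $S_r\otimes\Gamma_s\to S_{r+s}$.

Define $E=E(\mathcal H)$ by
$$E_t=\Gamma_t\oplus\bigoplus_{m\ge1}\int^\oplus_{0<t_1<\dots<t_m<t}\Gamma_{t_1}\otimes S_{t_2-t_1}\otimes\dots\otimes S_{t-t_m}\,dt_1\cdots dt_m .$$
This is a direct integral over finite sets $\omega=\{t_1,\dots,t_m\}$ of *defects*. The product concatenates two configurations and merges the last tensor factor of the first with the initial Fock factor of the second. It is unitary and associative.

The field $S^H_r$ has fundamental sections
$$1_{\{r\ge2^{-N}\}}\ \bigotimes_{n\ge N}\xi_n^H\otimes\mathrm e(b1_{[2^{-N},r]}),\tag{5}$$
where $b$ runs through a countable dense subset of $L^2(\mathbb R_+,K)$. Their inner products, and the matrix coefficients of the appending maps, are finite products of inner products of exponential vectors and vectors $\xi_n^H$. They are therefore Borel in the time variables and in $a$. Thus $E$ is a product system.

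Suppose a defect at $t$ has label $H$, and put $f_n=l_n^{-1}v1_{t+I_n}$. In the translated vector $\xi^H_n$, the field $\Phi(f_n)$ has mean $a$ and variance $l_n/4$. By (F4), on the corresponding summand of the fibre,
$$e^{is\Phi(f_n)}\longrightarrow e^{isa}\quad\text{strongly, for every }s\in\mathbb R.\tag{6}$$
Here we used that weak convergence of unitaries to a unitary is strong.

**Lemma 5.** *Every decomposable vector of $E_T$ lies in $\Gamma_T$. Hence $E$ has type $\mathrm{II}_{\dim K}$.*

*Proof.* Let $\eta$ be decomposable. For rational $q\in(0,T)$, write $\eta=\eta'_q\otimes\eta''_q$. For almost every $\omega\subset(0,q)$,
$$\eta(\omega)=\eta'_q(\omega)\otimes\eta''_q(\emptyset).$$
The vector $\eta_q''(\emptyset)$ is zero or decomposable in Fock space. So it is a multiple of an exponential vector.

Suppose $\eta\notin\Gamma_T$. Choose $\omega\neq\emptyset$ with $\eta(\omega)\ne0$ such that the identity holds for all rational $q\in(t,T)$, where $t=\max\omega$. Project onto a label $H$ of the last defect that gives a nonzero component, and normalize.

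The resulting state is coherent on every $[q,T]$ with $q>t$. So $\Phi(f_n)$ is Gaussian in this state with variance $1/(4l_n)\to\infty$. This contradicts (6). ∎

The next proposition proves Theorem B, in a stronger form needed later.

**Proposition 6.** *Congruent arrangements give isomorphic product systems. Conversely, if $E(\mathcal H)$ and $E(\mathcal H')$ are locally isomorphic, then $\mathcal H$ and $\mathcal H'$ are congruent.*

*Proof.* Let $g(x)=Ux+h$ be a congruence. The unitaries $\beta_I=W(h1_I)\Lambda(U)$ form an automorphism of the Fock system. Let $H$ have data $(v,a)$. Then $gH$ has data $(Uv,\,a+\operatorname{Re}\langle Uv,h\rangle)$. Up to a phase,
$$\beta_{I_n}\xi_n^H=W(b1_{I_n})\,\xi_n^{gH},\qquad b=h-\operatorname{Re}\langle Uv,h\rangle\,Uv .$$
Since $\operatorname{Re}\langle Uv,b\rangle=0$, the middle term of (4) vanishes at $f=ib1_{I_n}$. Therefore
$$|\langle\xi_n^{gH},\beta_{I_n}\xi^H_n\rangle|=e^{-\Sigma(ib1_{I_n})/2}\ge e^{-\|b\|^2l_n/2}.$$
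Choose phases $z_n$ making $\langle\xi_n^{gH},z_n\beta_{I_n}\xi^H_n\rangle$ positive. Since $\sum l_n<\infty$, (F4) shows that
$$z_0\cdots z_{N-1}\ \bigotimes_{n\ge N}(z_n\beta_{I_n})\otimes\beta_{[2^{-N},r]}$$
is a unitary $S^H_r\to S_r^{gH}$. It is independent of $N$, measurable in $r$, and compatible with appending. These unitaries and $\beta$ give an isomorphism $E(\mathcal H)\cong E(\mathcal H')$.

Conversely, let $\theta:E_T\to E'_T$ be a local isomorphism. By Lemma 5, the projection "there is no defect in $I$" is the projection onto the span of the decomposable vectors in the tensor factor belonging to $I$. So $\theta$ intertwines these projections. They generate the diagonal algebra over configurations, and hence $\theta=\int^\oplus\theta(\omega)\,d\omega$. The same holds for the tensor factors of $\theta$.

By (F3), $\theta(\emptyset)=cW(h)\Lambda(U)$, where $h\in L^2([0,T],K)$ and $U=(U(s))_s$. For rational $q$, factor $\theta=\theta'_q\otimes\theta''_q$. Then
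$$\theta(\emptyset)=\theta_q'(\emptyset)\otimes\theta_q''(\emptyset),\qquad\theta(\{t\})=\theta'_q(\{t\})\otimes\theta''_q(\emptyset)\quad\text{for a.e. }t<q.\tag{7}$$
Fix $t\in(0,T)$ such that $\theta(\{t\})$ is unitary and (7) holds for all rational $q\in(t,T)$. We also require $t$ to be a Lebesgue point of the countably many functions $\langle U(s)v,v'\rangle$ and $\langle U(s)v,h(s)\rangle$, where $v,v'$ are unit normals of the two arrangements. Put
$$g(x)=U(t)x+h(t).$$

Suppose the block $R:\Gamma_t\otimes S^H_{T-t}\to\Gamma_t\otimes S^{H'}_{T-t}$ of $\theta(\{t\})$ is nonzero. We claim that $gH=H'$. Let $(v,a)$ and $(v',a')$ be the data of $H$ and $H'$. By (7), for large $n$,
$$Re^{is\Phi(f_n)}=e^{isA_n}R,\qquad A_n=\Phi(Uf_n)-\operatorname{Re}\langle Uf_n,h\rangle .$$
By (6), $A_n$ converges in law to $a$ in any unit vector in the range of $R$. The observable $A_n$ is localized in $t+I_n$. So by (F4), its law in the translated vector $\xi_n^{H'}$ also converges to the point mass at $a$.

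That law is Gaussian. Let $c_n$ and $d_n$ be the averages over $t+I_n$ of $\operatorname{Re}\langle U(s)v,v'\rangle$ and $\operatorname{Re}\langle U(s)v,h(s)\rangle$. The mean is $a'c_n-d_n$. By (4), the variance is at least $(1-c_n^2)/(4l_n)$. Hence
$$c_n^2\to1,\qquad a'c_n-d_n\to a .$$
Since $t$ is a Lebesgue point and $t+I_n\subset[t,t+2l_n]$, the averages converge to the values at $t$. The first limit gives $U(t)v=\pm v'$. Change the sign of $(v',a')$ if necessary, so that $U(t)v=v'$. The second limit gives $a'=a+\operatorname{Re}\langle v',h(t)\rangle$. Thus $gH=H'$.

A unitary has a nonzero block in every row and every column. Therefore $g\mathcal H=\mathcal H'$. ∎

## 6. Changing the type

### A Brownian time change

Let $\mu_t$ be the law of the zero set in $[0,t]$ of Brownian motion started at $1$. We use the following classical facts [RY; T1; L, §4.4].

- Concatenation identifies the measure class of $\mu_s\otimes\mu_t$ with that of $\mu_{s+t}$. The density $\Delta_{s,t}=d(\mu_s\otimes\mu_t)/d\mu_{s+t}$ has a jointly Borel version.
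- Almost surely, $Z$ is Lebesgue null, has no isolated points, and misses any given time. On $\{Z\ne\emptyset\}$, the law of $\min Z$ is absolutely continuous.
- Local time is a Borel function $L(Z)$ of the zero set, by Lévy's formula counting long complementary intervals. Almost surely it is finite, additive under concatenation, and positive exactly when $Z\neq\emptyset$. The function $s\mapsto L(Z\cap[0,s])$ is almost surely continuous.

For any product system $E$, following [L, §6.4], define a product system $\hat E$ by
$$\hat E_t=\int^\oplus E_{L(Z)}\,d\mu_t(Z),\qquad(xy)\big(Z_1\cup(s+Z_2)\big)=\Delta_{s,t}^{1/2}\,x(Z_1)\,y(Z_2).$$
It has the normalized unit $u_t=\mu_t(\{\emptyset\})^{-1/2}1_{\{\emptyset\}}$. An isomorphism $E\cong E'$ induces an isomorphism $\hat E\cong\hat E'$ preserving $u$.

The system $\hat E$ has type II₀. Indeed, let $v$ be a normalized unit, and write $|\langle u_t,v_t\rangle|^2=e^{-ct}$. Under $\|v_t(Z)\|^2d\mu_t$, the set $Z$ meets on average $n(1-e^{-ct/n})\le ct$ of the $n$ equal subintervals of $[0,t]$. So $Z$ is almost surely finite, hence empty, and $v_t\in\mathbb Cu_t$.

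For compact $C\subset[0,1]$, let $P_C\in B(\hat E_1)$ be multiplication by $1_{\{Z\cap C=\emptyset\}}$.

**Lemma 7.** *For every interval $[p,q]\subset[0,1]$ and every $\delta>0$, the projection $P_{[p,q]}$ is the infimum of the projections $P_C$ over compact Lebesgue null sets $C\subset[p,q]$ of diameter less than $\delta$.*

*Proof.* Let $C_0$ be the middle-thirds Cantor set and $\nu$ its natural measure. Since $\log2/\log3>1/2$, the energy $\iint|s-s'|^{-1/2}d\nu\,d\nu$ is finite. For Brownian motion $\mathsf B$ started at $0$, $r\in[1,2]$ and $0<\varepsilon\le1$, put
$$M_\varepsilon=\frac1{2\varepsilon}\int1_{\{|\mathsf B_{r+s}|\le\varepsilon\}}\,d\nu(s).$$
The Gaussian densities give a uniform positive lower bound for $\mathbb EM_\varepsilon$. They also bound $\mathbb EM_\varepsilon^2$ by a constant times the energy. Apply Cauchy–Schwarz and let $\varepsilon\to0$. It follows that $\mathsf B$ vanishes somewhere on $r+C_0$ with probability at least some $p_0>0$ independent of $r$.

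Let $\tau$ be the first zero after $p$ of the original Brownian motion. Choose rationals $r_n\in[\tau+2^{-n},\tau+2^{1-n}]$ measurably in $\tau$. Condition on $\tau$. By scaling and the strong Markov property, each set $r_n+2^{-n}C_0$ contains a zero with probability at least $p_0$. So infinitely many do with probability at least $p_0$, and hence with probability one by Blumenthal's law.

Thus, almost surely, if $Z$ meets $[p,q]$, then it meets arbitrarily small rational affine copies of $C_0$ inside $[p,q]$. There are only countably many such copies, and the lemma follows. ∎

### Cancellation

For a product system $F$ and compact $C\subset[0,1]$, let $N_C(F)\subset B(F_1)$ be the von Neumann algebra generated by the algebras of closed intervals disjoint from $C$. Call $F$ *regular* if $N_C(F)=B(F_1)$ whenever $C$ is Lebesgue null.

The one-dimensional system is regular. So are Fock systems, because the Weyl operators are irreducible and depend continuously on the test function.

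**Proposition 8.** *If $F$ is regular and $\hat E\otimes F\cong\hat E'\otimes F$, then $E$ and $E'$ are locally isomorphic.*

*Proof.* Let $(\theta_t)$ be an isomorphism, and let $C\subset[0,1]$ be compact and null.

Since $\min Z$ has an absolutely continuous law, the event $Z\subset C$ agrees almost surely with $Z=\emptyset$. So the rank-one projection onto $u_1$ is the infimum of the $P_I$ over intervals $I$ disjoint from $C$. It therefore belongs to $N_C(\hat E)$.

Its central support there is the projection onto $\overline{N_C(\hat E)u_1}$. This projection is $P_C$. Indeed, for a finite union $O$ of intervals disjoint from $C$, the corresponding algebra generates from $u_1$ exactly the vectors supported on $\{Z\subset O\}$. Every compact $Z$ disjoint from $C$ lies in such an $O$.

The central support of a minimal projection is a minimal central projection. Hence $P_C\otimes1$ is a minimal central projection of
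$$N_C(\hat E\otimes F)=N_C(\hat E)\,\bar\otimes\,B(F_1).$$
So is $\theta_1^*(P'_C\otimes1)\theta_1$. These two projections are therefore equal or orthogonal.

Fix a unit vector $\xi\in\hat E_1\otimes F_1$. The laws of $Z$ in $\xi$ and in $\theta_1\xi$ give probability zero to hitting any fixed time. By compactness, there is $\delta>0$ such that both give probability less than $1/2$ to hitting any compact set of diameter less than $\delta$. For such $C$, the two projections cannot be orthogonal, so they are equal.

By Lemma 7, $\theta_1$ intertwines all the projections $P_{[p,q]}\otimes1$. So $\theta_1$ decomposes over $Z$, and so do its factors $\theta_q$ and $\theta_{1-q}$. Fix a typical nonempty $Z$, and put $T=L(Z)>0$ and $L_q=L(Z\cap[0,q])$. Then
$$\theta_1(Z):E_T\otimes F_1\to E'_T\otimes F_1$$
is unitary. For all rational $q$, it carries $\mathcal A_{[0,L_q]}\bar\otimes\mathcal A^F_{[0,q]}$ onto $\mathcal A'_{[0,L_q]}\bar\otimes\mathcal A^F_{[0,q]}$.

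If a rational interval $[p,q]$ misses $Z$, then $L_p=L_q$. Taking relative commutants shows that $\theta_1(Z)$ carries $1\otimes\mathcal A^F_{[p,q]}$ onto $1\otimes\mathcal A^F_{[p,q]}$. Since $Z$ is null and $F$ is regular, these algebras generate $1\otimes B(F_1)$.

Thus $\theta_1(Z)=\phi\otimes\psi$ for unitaries $\phi:E_T\to E'_T$ and $\psi\in B(F_1)$, and $\phi\mathcal A_{[0,L_q]}\phi^*=\mathcal A'_{[0,L_q]}$. The numbers $L_q$ are dense in $[0,T]$. By (F2), $\phi$ is a local isomorphism. ∎

### A regular system of type III

**Lemma 9.** *There is a regular product system of type III that is isomorphic to its complex conjugate.*

*Proof.* Take $K=\mathbb C$. For $n\ge3$, let $g_{n,t}\in\Gamma_t$ be the two-particle vector $1_{\{|x-y|\le1/n\}}$ on $[0,t]^2$. Let $\psi_{n,t}$ be the normalization of $\Omega+g_{n,t}$.

The difference $(\Omega+g_{n,s})(\Omega+g_{n,t})-(\Omega+g_{n,s+t})$ has two terms. The four-particle term has squared norm at most $4st/n^2$. The term of pairs straddling $s$ has squared norm at most $1/n^2$. All inner products here are real, so
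$$1-\langle\psi_{n,s}\psi_{n,t},\psi_{n,s+t}\rangle=O(n^{-2}).$$
By (F4), the spaces $F_t=\bigotimes_{n\ge3}(\Gamma_t,\psi_{n,t})$ carry a unitary associative product, defined factor by factor. Its matrix coefficients on elementary sections are convergent products of Borel functions. So $F$ is a product system.

The system is self-conjugate because the $\psi_{n,t}$ are real. For null $C$, the algebra $N_C(F)$ contains $B(\Gamma_1)$ in every tensor factor, so $F$ is regular.

Suppose $F$ had a unit $\eta$. By (F1), in the $n$-th factor $\eta_1$ would be fixed by the projection onto a coherent vector $\phi_n=W(z_n1_{[0,1]})\Omega$. Put $m_n=\int g_{n,1}=\|g_{n,1}\|^2$, which lies in $[1/n,2/3]$. Then
$$|\langle\psi_{n,1},\phi_n\rangle|\le\frac{e^{-|z_n|^2/2}\big(1+|z_n|^2m_n/\sqrt2\big)}{\sqrt{1+m_n}}\le\Big(1+\frac1n\Big)^{-1/2}.$$
Every tail product of these numbers is zero. So the product of all the projections vanishes on a total set, and hence is zero. But it fixes $\eta_1\ne0$, a contradiction. ∎

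## 7. Proof of Theorem A

**Part 1.** Choose $F$ according to the type:

- for II₀, the one-dimensional system;
- for IIₙ with $1\le n\le\infty$, the Fock system of index $n$;
- for III, the system of Lemma 9.

Put $E^X=E(\mathcal H_X)$. By (F1), $\hat E^X\otimes F$ has the required type. Propositions 4, 6 and 8 give
$$X\text{ is homeomorphic to }X'\iff\hat E^X\otimes F\cong\hat E^{X'}\otimes F .$$

It remains to produce semigroups in a Borel way. The hyperplanes of $\mathcal H_X$ have a fixed index set, fixed normals, and offsets continuous in $X$. So the sections (5) make $S_r$ a Borel field over $(X,r)$, with Borel appending maps. Countable sums, tensor products, and direct integrals against Borel families of measures preserve Borel fields and Borel fields of operators. Hence $\hat E^X_t$, its product and its unit $u$ are jointly Borel in $X$ and the time variables.

Let $M^X$ be the inductive limit of the spaces $\hat E^X_t$ under $x\mapsto xu_s$. Left multiplication gives unitaries $\hat E^X_t\otimes M^X\to M^X$. Transporting $b\mapsto1\otimes b$ through them gives Arveson's E₀-semigroup $\beta^X$, whose product system is $\hat E^X$ [A1].

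The limit may be taken along the integers, so $(M^X)$ is a Borel field. Gram–Schmidt identifies it with the constant field $\ell^2$, and then $X\mapsto\beta^X$ is Borel. Let $\alpha^X$ be the tensor product of $\beta^X$ with one fixed semigroup whose product system is $F$. This proves Part 1.

For homeomorphic $X$ and $X'$, our isomorphism $\hat E^X\cong\hat E^{X'}$ preserves $u$. So $\beta^X$ and $\beta^{X'}$ are even conjugate. Thus $X\mapsto\beta^X$ also reduces homeomorphism to conjugacy, which proves the second assertion of Theorem C.

**Part 2.** We first show that a product system is determined by its rational times. Suppose $\theta_q:E_q\to E_q'$, for $q\in\mathbb Q_{>0}$, are multiplicative unitaries.

For real $t$ and an integer $n>t$, (F2) shows that $\operatorname{Ad}\theta_n$ carries $\mathcal A_{[0,t]}$ onto $\mathcal A'_{[0,t]}$. This defines an isomorphism $\phi_t:B(E_t)\to B(E'_t)$, independent of $n$.

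The unitary $\theta_n$ intertwines the rational flips, and hence all flips by (F2). For $b\in B(E_t)$ and $s+t<n$, we have $\tau_s(b\otimes1)\tau_s^*=1_{E_s}\otimes b\otimes1$. It follows that $\phi_{s+t}=\phi_s\otimes\phi_t$.

Write $\phi_t=\operatorname{Ad}U_t$. The unitaries $U_t$ can be chosen measurably: take matrix coefficients of $\theta_{\lfloor t\rfloor+1}$ in its second tensor factor, with respect to measurable bases, and normalize the first nonzero one. Then $U_s\otimes U_t=m(s,t)U_{s+t}$ for a Borel 2-cocycle $m$. By (F1), a change of phases makes $(U_t)$ an isomorphism.

Now let $\alpha$ be an E₀-semigroup, and fix a unit vector $e\in\ell^2$. Evaluating intertwiners at $e$ identifies its product system with the spaces $\alpha_t(|e\rangle\langle e|)\ell^2$. The product of $\xi$ in degree $s$ and $\eta$ in degree $t$ becomes $\alpha_s(|\eta\rangle\langle e|)\xi$.

Gram–Schmidt therefore assigns to $\alpha$, in a Borel way, multiplication unitaries $V_{p,q}:\ell^2\otimes\ell^2\to\ell^2$ for $p,q\in\mathbb Q_{>0}$. By the preceding argument, two semigroups are cocycle conjugate exactly when these families lie in one orbit of the continuous action
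$$(\theta\cdot V)_{p,q}=\theta_{p+q}V_{p,q}(\theta_p\otimes\theta_q)^*$$
of the Polish group $U(\ell^2)^{\mathbb Q_{>0}}$. This proves Part 2. The final assertion of the theorem follows from [Z]. ∎

## 8. Proof of Theorem D

**Part 1.** Let $K=\mathbb C$, and let $\mathcal H$ consist of the three lines bounding a scalene triangle. Motions of $\mathbb C$ preserve orientation, so $\mathcal H$ is not congruent to its mirror image $\overline{\mathcal H}$.

Complex conjugation on Fock space sends $\xi_n^H$ to $\xi_n^{\bar H}$. So the conjugate of $E(\mathcal H)$ is $E(\overline{\mathcal H})$. Each system $F$ used in Section 7 is self-conjugate. Hence the conjugate of $\widehat{E(\mathcal H)}\otimes F$ is $\widehat{E(\overline{\mathcal H})}\otimes F$. By Propositions 8 and 6, these two systems are not isomorphic.

On the other hand, the $L^2$-system of a measure type is always self-conjugate, through complex conjugation of functions.

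**Part 2.** For a unit $u$, let $P_I^u\in\mathcal A_I$ project the tensor factor belonging to $I$ onto the line of $u_{|I|}$. These projections determine a projection-valued measure on closed sets $Z\subset[0,1]$, sending $\{Z\cap I=\emptyset\}$ to $P_I^u$. Its measure class is $\mathcal M^{E,u}$ [L, §3.4].

Let $E^a$ be the system of the single line $\{\operatorname{Re}x=a\}$ in $\mathbb C$. By Theorem B, $E^0\cong E^1$. It therefore suffices to show that their vacuum units have different measure types.

For the vacuum, $Z$ consists of the defects and the positions of the Fock particles. Its only possible limit points are defects. Consider the event
$$\mathcal O=\{\text{for some }t\in Z,\ \#(Z\cap(t+I_n))\text{ is odd for infinitely many }n\}.$$
Such a $t$ must be a defect.

The parity operator is $\Lambda(-1)$, and it fixes each squeezed vacuum $\chi$. By (4),
$$\langle\xi_n,\Lambda(-1)\xi_n\rangle=\langle\chi,W(-2a1_{I_n})\chi\rangle=e^{-2a^2/l_n}.$$
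If $a=0$, every $\xi_n$ is even. The particle count is then eventually even in every state, so $\mathcal O$ is null. If $a=1$, (F4) shows that after a defect the probability of an odd count tends to $1/2$, so $\mathcal O$ is not null. ∎

## References

[A1] W. Arveson, *Continuous analogues of Fock space*, Mem. Amer. Math. Soc. 80 (1989), no. 409.

[A2] W. Arveson, *Noncommutative Dynamics and E-Semigroups*, Springer, 2003.

[AW] H. Araki and E. J. Woods, Complete Boolean algebras of type I factors, *Publ. RIMS* 2 (1966).

[DLP] L. Ding, R. Li and B. Peng, Complete orbit equivalence relation and non-universal Polish groups, arXiv:2601.13030.

[F] R. Floricel, Factorizing random sets and type III Arveson systems, arXiv:2603.07838.

[G] S. Gao, *Invariant Descriptive Set Theory*, CRC Press, 2009.

[GP] S. Gao and V. Pestov, On a universality property of some abelian Polish groups, *Fund. Math.* 179 (2003), 1–15.

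[Gu] A. Guichardet, *Symmetric Hilbert Spaces and Related Topics*, Lecture Notes in Math. 261, Springer, 1972.

[I] M. Izumi, E₀-semigroups: around and beyond Arveson's work, *J. Operator Theory* 68 (2012), 335–363.

[L] V. Liebscher, *Random sets and invariants for (type II) continuous tensor product systems of Hilbert spaces*, Mem. Amer. Math. Soc. 199 (2009). Section numbers refer to the June 2003 version, arXiv:math/0306365.

[RY] D. Revuz and M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed., Springer, 1999.

[S] M. Sabok, Completeness of the isomorphism problem for separable C\*-algebras, *Invent. Math.* 204 (2016).

[T1] B. Tsirelson, Non-isomorphic product systems, arXiv:math/0210457.

[T2] B. Tsirelson, On automorphisms of type II Arveson systems (probabilistic approach), arXiv:math/0411062.

[U] V. V. Uspenskij, A universal topological group with a countable base, *Funct. Anal. Appl.* 20 (1986).

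[Z] J. Zielinski, The complexity of the homeomorphism relation between compact metric spaces, *Adv. Math.* 291 (2016).
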